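# Kleene's propositional realizability logic is undecidable and lacks the finite model property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the set of propositional formulas realizable in the sense of Kleene is undecidable and does not have the finite model property. Both results hold for the standard variants of the notion, for the propositional logic of the effective topos, and for the propositional logic of Markov's arithmetic. The main tool turns unsatisfiability in inquisitive team semantics into realizers.

## 1. Introduction

In inquisitive logic a dependency between questions is an implication, witnessed by a function from answers to answers. Ciardelli, Iemhoff and Yang [3] develop this idea over intuitionistic logic. In their system every question has finitely many answers, and the logic is decidable. If any set of numbers may be the set of correct answers to a question, and dependencies must be witnessed by algorithms, one obtains Kleene's realizability [6].

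Write $e\cdot a$ for the result of program $e$ on input $a$. A *valuation* $V$ assigns a subset of $\mathbb N$ to each variable. It extends to formulas by $V(\bot)=\emptyset$ and

$$
\begin{aligned}
V(\varphi\wedge\psi)&=\{\langle a,b\rangle : a\in V(\varphi),\ b\in V(\psi)\},\\
V(\varphi\vee\psi)&=\{\langle 0,a\rangle : a\in V(\varphi)\}\cup\{\langle 1,b\rangle : b\in V(\psi)\},\\
V(\varphi\to\psi)&=\{e : e\cdot a \text{ is defined and in } V(\psi)\text{ for all } a\in V(\varphi)\}.
\end{aligned}
$$

The members of $V(\varphi)$ *realize* $\varphi$. For arithmetical formulas we use Kleene's definition, which has the same propositional clauses. There are several natural logics:

- $\mathbf R_{\rm abs}$: one number realizes $\varphi$ under every valuation. This is the propositional logic of the effective topos [5].
- $\mathbf R_{\rm un}$: one number realizes every closed arithmetical instance of $\varphi$.
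- $\mathbf R_{\rm ef}$: an algorithm computes a realizer from every closed arithmetical instance.
- $\mathbf R$: the universal closure of every arithmetical instance is realizable.
- $\mathbf L_{\rm MA}$: every closed arithmetical instance is provable in Markov's arithmetic $\mathsf{MA}=\mathsf{HA}+\mathsf{MP}+\mathsf{ECT}_0$.

Clearly $\mathbf R_{\rm abs}\subseteq\mathbf R_{\rm un}\subseteq\mathbf R_{\rm ef}\subseteq\mathbf R$. Also $\mathbf L_{\rm MA}\subseteq\mathbf R_{\rm ef}$, since realizers can be computed from $\mathsf{MA}$-proofs [13, §3.2].

### Previous results

All these logics contain intuitionistic logic. Rose [12] showed in 1953 that some realizable formulas are not intuitionistically provable. Many further examples were found, but no description of the logic; see Plisko's survey [11]. Plisko [10] proved that *predicate* realizability logic is not arithmetical. The characterization of $\mathbf L_{\rm MA}$ is recorded as open in [8, §5.2].

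The finite analogue of realizability is Medvedev's logic, the schematic fragment of inquisitive logic [4]. In 2026 Almeida and Knudstorp [1] and Pawlowski [9] proved it undecidable, and [1] does the same for Skvortsov's logic of infinite problems. These results do not settle the case of realizability. A realizer may diverge on incorrect inputs, and even the Kreisel–Putnam law, the basic law of those logics, is not realizable. Problem 6.7 of [1] asks whether realizability logic is decidable and whether it has the finite model property.

### New results

We answer both questions negatively. Put $\mathbf L_0=\mathbf R_{\rm abs}\cap\mathbf L_{\rm MA}$. All five logics lie between $\mathbf L_0$ and $\mathbf R$.

**Theorem A.** From a Turing machine $M$ one can compute a propositional formula $\varphi_M$ such that $\varphi_M\in\mathbf L_0$ if $M$ halts on the blank tape, and $\varphi_M\notin\mathbf R$ otherwise. Hence every set of formulas between $\mathbf L_0$ and $\mathbf R$ is $\Sigma^0_1$-hard, and in particular undecidable.

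**Theorem B.** Some formula outside $\mathbf R$ is valid in every finite Heyting algebra that validates $\mathbf L_0$. Hence no logic between $\mathbf L_0$ and $\mathbf R$ has the finite model property.

The proof of Theorem B also shows that Skvortsov's logic lacks the finite model property (Section 7).

Encoding tilings by sorted points of a team frame follows [1, 9], and the term "demand" is from [9]. We use the recursion theorem as in the Kreisel–Lacombe–Shoenfield theorem [7]: a program changes its behaviour once another program has committed itself about it. The main new step is Theorem 1. It gives an algorithm that either produces a realizer or, by running forever, yields a team model.

**Notation.** The realizers of $\varphi_1\vee\dots\vee\varphi_m$ are written $\iota_j a$, where $a$ realizes $\varphi_j$. We say that $\iota_j a$ *selects* $\varphi_j$. A program for the constant function with value $a$ is written $\kappa a$. Note that $V(\neg\varphi)$ is $\mathbb N$ if $V(\varphi)=\emptyset$, and is empty otherwise.

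## 2. Team specifications and their translation

Fix $k\ge3$ *sorts* $1,\dots,k$. *Team formulas* are built from variables and constants $n_1,\dots,n_k$ with $\wedge,\vee,\to$.

A *team model* is a set $W$ of points, each with a sort, together with a downward closed family of finite subsets of $W$ for each variable. A *team* is a finite subset of $W$. Support is defined by the inquisitive clauses, with $\vee$ as inquisitive disjunction:

- $t\models p$ iff $t$ belongs to the family of $p$.
- $t\models n_\sigma$ iff $t$ has no point of sort $\sigma$.
- $t\models A\wedge B$ iff $t\models A$ and $t\models B$.
- $t\models A\vee B$ iff $t\models A$ or $t\models B$.
- $t\models A\to B$ iff every $s\subseteq t$ that supports $A$ supports $B$.

Support passes to subteams. We allow the family of a variable to be empty.

A *specification* $S$ consists of a team formula $H$, one *initial demand* $(\sigma,A,\rho)$, and finitely many *extension demands* $(B,\sigma,A,\rho)$. In each demand $\sigma\ne\rho$ are sorts and $A,B$ are team formulas. A team model is a *model of $S$* if:

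- every team supports $H$;
- for the initial demand, there are points $w,w'$ of sorts $\sigma,\rho$ with $\{w,w'\}\models A$;
- for each extension demand and each $w$ of sort $\sigma$ with $\{w\}\models B$, there is $w'$ of sort $\rho$ with $\{w,w'\}\models A$.

Take new variables $e_1,\dots,e_k,g$. The *sort of a valuation* $V$ is the least $\sigma$ with $V(e_\sigma)\neq\emptyset$, or $0$ if there is none. For $1\le\sigma\le k$ put

$$
N_0=\neg\neg(e_1\vee\dots\vee e_k),\qquad N_\sigma=\neg(\neg e_1\wedge\dots\wedge\neg e_{\sigma-1}\wedge e_\sigma),
$$

$$
G_\sigma=\neg N_\sigma\to g,\qquad G=G_1\vee\dots\vee G_k .
$$

We use two facts throughout:

- For $0\le\sigma\le k$, the set $V(N_\sigma)$ is empty if $V$ has sort $\sigma$, and is $\mathbb N$ otherwise.
- For $1\le\sigma\le k$, we have $V(G_\sigma)=\mathbb N$ whenever $V$ does not have sort $\sigma$.

Translate team formulas by $p^\circ=p\vee N_0$ and $n_\sigma^\circ=N_\sigma\vee N_0$, commuting with the connectives. By induction on $A$ there is a number $d_A$ that realizes $A^\circ$ under every valuation of nonzero sort. Write

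$$T_{\sigma\rho}(A)\;=\;A^\circ\to N_\sigma\vee N_\rho\vee N_0 .$$

Let $\Gamma_S$ be the conjunction of the following formulas:

1. $H^\circ$;
2. $N_0\to G$;
3. $T_{\sigma\rho}(A)\to G_\sigma\vee G_\rho$, for the initial demand;
4. $(N_\rho\to B^\circ)\wedge T_{\sigma\rho}(A)\to N_\sigma\vee G_\rho$, for each extension demand.

Finally, let $\Phi_S=\Gamma_S\to G$.

## 3. Unsatisfiable specifications give realizers

**Theorem 1.** If $S$ has no model, then $\Phi_S\in\mathbf L_0$.

### 3.1 The algorithm

The input is a number $h$, intended to realize $\Gamma_S$. Let $h_H$ and $h_0$ be its components for (1) and (2), and $h_D$ its component for the demand $D$. The algorithm does not know the valuation.

Let $\mathrm{Sub}$ consist of the constants $n_\sigma$ and the subformulas of the team formulas in $S$. A *token of type $A$* is a pair $(A,a)$ with $A\in\mathrm{Sub}$ and $a\in\mathbb N$.

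A *condition* is a pair $c=(\sigma,F)$, where $1\le\sigma\le k$ and $F$ is a finite set of tokens. It stands for the guess that the valuation has sort $\sigma$ and that $a$ realizes $A^\circ$ for each $(A,a)\in F$. Write $c+\tau$ for $(\sigma,F\cup\{\tau\})$.

A token *follows from* $(\sigma,F)$ if it is $(H,h_H)$, or is $(n_\rho,\iota_1 0)$ with $\rho\ne\sigma$, or arises from tokens in $F$ by one of these steps:

- from $(A,a)$ and $(B,b)$ to $(A\wedge B,\langle a,b\rangle)$, or from the latter to either of the former;
- from $(A_j,a)$ to $(A_1\vee A_2,\iota_j a)$, or conversely;
- from $(A\to B,f)$ and $(A,a)$ to $(B,f\cdot a)$, when $f\cdot a$ is defined.

This relation is recursively enumerable.

The algorithm runs a process that declares conditions *dead*, closes *experiments*, and announces *answers*. At most one action is performed at each stage. By dovetailing, every action that remains enabled is eventually performed. The algorithm outputs the first answer announced.

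The simple actions are:

- **(R1)** If $(\sigma,F)$ is dead and $F\subseteq F'$, declare $(\sigma,F')$ dead.
- **(R2)** Declare dead a condition of sort $\sigma$ that contains a token $(n_\sigma,\iota_1u)$.
- **(R3)** If $\tau$ follows from $c$ and $c+\tau$ is dead, declare $c$ dead.
- **(R4)** If $h_0\cdot0$ converges to a number $\iota_\sigma u$ with $1\le\sigma\le k$, announce that number.

The remaining actions close experiments. Each experiment can be closed at most once. It has a *trigger*, a *default value*, and a program $f$. On input $a$, the program $f$ simulates the process from the beginning. After each stage it returns the default value if its experiment has been closed. Otherwise it consults the trigger, which may prescribe a value on the basis of the conditions dead so far. If no value is prescribed, the simulation continues.

**Implication experiments.** There is one for each choice of the following data:

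- a formula $A\to B\in\mathrm{Sub}$ and conditions $c_1,\dots,c_m$, where $m\geq0$;
- a family $\mathcal I$ of subsets of $\{1,\dots,m\}$;
- numbers $b_I$ for $I\in\mathcal I$, such that $c_i$ contains $(B,b_I)$ whenever $i\in I$.

On input $a$, the trigger prescribes $b_I$ for the first $I\in\mathcal I$, if any, such that $c_i+(A,a)$ is dead for all $i\notin I$. The default value is $d_B$.

Once some $c_i+(A\to B,f)$ is dead, the experiment may be closed, with the effect that this $c_i$ is declared dead.

**Demand experiments.** For the initial demand $D=(\sigma,A,\rho)$ there is one experiment. It has $c=(\sigma,\emptyset)$ and *test value* $h_D\cdot f$. For an extension demand $D=(B,\sigma,A,\rho)$ there is one for each condition $c$ of sort $\sigma$ and each token $(B,b)$ in $c$. Its test value is $h_D\cdot\langle\kappa b,f\rangle$.

On input $a$, the trigger prescribes $\iota_10$ if $c+(A,a)$ is dead. Failing that, it prescribes $\iota_20$ if $(\rho,\{(A,a)\})$ is dead. The default value is $\iota_30$. These three values select $N_\sigma$, $N_\rho$ and $N_0$ respectively.

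The experiment may be closed once the test value has converged to some $\iota_1u$ or $\iota_2u$. The effect is as follows:

- For $\iota_2u$, announce $\iota_\rho u$.
- For $\iota_1u$, announce $\iota_\sigma u$ if $D$ is initial, and declare $c$ dead if $D$ is an extension demand.

The programs $f$ are computable from their parameters and an index of the process. The process therefore exists, uniformly in $h$, by the recursion theorem.

### 3.2 Correctness

Fix a valuation $V$ under which $h$ realizes $\Gamma_S$. A token $(A,a)$ is *true* if $a\in V(A^\circ)$. A condition is *true* if its sort is the sort of $V$ and all its tokens are true.

**Lemma 2.** No true condition is declared dead, and every answer realizes $G$.

*Proof.* We use induction on stages. Rules (R1) and (R2) are clear. Rule (R3) is correct because a token that follows from a true condition is true. For (R4), if $V$ has nonzero sort then $0$ realizes $N_0$, so $h_0\cdot0$ realizes $G$. If $V$ has sort $0$, every $\iota_\sigma u$ realizes $G$.

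When an experiment is closed, its program is total. Each value is either the default or was prescribed on the basis of earlier deaths, to which the induction hypothesis applies.

Suppose that closing an implication experiment kills a true condition $c_i$. Then $V$ has nonzero sort, so $d_B$ realizes $B^\circ$. Let $(A,a)$ be true. Then $c_i+(A,a)$ is true, so it has not died earlier. If the trigger prescribed $f\cdot a=b_I$, it follows that $i\in I$, and so $(B,b_I)$ is true. Thus $f$ realizes $A^\circ\to B^\circ$. But then $c_i+(A\to B,f)$ is a true condition that died earlier, a contradiction.

Now suppose a demand experiment is closed. We claim:

> If $c$ is true, or if $V$ has sort $\rho$, then the test value realizes the consequent of the corresponding formula (3) or (4).

Let $(A,a)$ be true. If $c$ is true, then $c+(A,a)$ has not died earlier, so $f\cdot a$ selects $N_\rho$ or $N_0$. Both are correct in sort $\sigma$. If $V$ has sort $\rho$, then $(\rho,\{(A,a)\})$ has not died earlier, so $f\cdot a$ selects $N_\sigma$ or $N_0$. Both are correct in sort $\rho$. In either case $f$ realizes $T_{\sigma\rho}(A)$.

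For an extension demand, $\kappa b$ also realizes $N_\rho\to B^\circ$. In the first case this is because $(B,b)$ is true, and in the second it holds vacuously. The claim follows.

If $c$ is true, the claim shows that the test value cannot select $N_\sigma$, so $c$ is not killed. An answer $\iota_\rho u$ is correct by the claim if $V$ has sort $\rho$, and trivially otherwise. The same holds for an answer $\iota_\sigma u$ from the initial demand, since $(\sigma,\emptyset)$ is true when $V$ has sort $\sigma$. ∎

### 3.3 Termination

**Lemma 3.** If no answer is ever announced, then $S$ has a model.

*Proof.* By (R4), $V$ has sort $0$. Call a condition *good* if its tokens are true and it never dies. We first establish two facts.

**(a)** *If $c$ is good and $\tau$ follows from $c$, then $c+\tau$ is good.*

The token $\tau$ is true, and (R3) shows that $c+\tau$ never dies.

**(b)** *Consider the initial demand experiment, or an extension demand experiment whose condition $c$ is good. There is a token $(A,a)$ such that $c+(A,a)$ and $(\rho,\{(A,a)\})$ are both good.*

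The experiment is never closed, since closing it would announce an answer or kill $c$. So all values of $f$ select $N_\sigma$ or $N_\rho$, and both are correct in sort $0$. If $f$ converged on all of $V(A^\circ)$, it would realize $T_{\sigma\rho}(A)$. In the extension case $\kappa b$ realizes $N_\rho\to B^\circ$ as well. The test value would then converge to some $\iota_ju$, and the experiment would be closed. Hence $f$ diverges on some $a\in V(A^\circ)$, which means that neither of the two conditions ever dies.

**The construction.** We build an increasing sequence of finite lists $c_1,c_2,\dots$ of good conditions. A step may add tokens to conditions and append new conditions. We call these *steps* to distinguish them from the stages of the process. This construction need not be computable.

For a finite set $t$ of indices, a token $\tau$ is *addable to $t$* if it is true and $c_i+\tau$ is good for every $i\in t$.

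Start with the two conditions that (b) gives for the initial demand. Then attend to each of the following tasks infinitely often, skipping it while it mentions an index not yet present.

- For a finite set $t$ and $A\in\mathrm{Sub}$: if some token of type $A$ is addable to $t$, add one such token to all $c_i$ with $i\in t$.
- For an index $i$ and an extension demand $(B,\sigma,A,\rho)$: if $c_i$ has sort $\sigma$ and contains a token of type $B$, take $(A,a)$ from (b), add it to $c_i$, and append $(\rho,\{(A,a)\})$.

Let $W$ be the set of all indices used, each with the sort of its condition. Write $t\Vdash A$ if some true token of type $A$ eventually belongs to every $c_i$ with $i\in t$. This relation is downward closed in $t$.

By (R1), a token that is not addable to $t$ never becomes addable later. The first kind of task therefore gives:

**(c)** *If $t\nVdash A$, then at all sufficiently late steps no token of type $A$ is addable to $t$.*

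Make $W$ a team model by assigning $\{t:t\Vdash p\}$ to each variable $p$. We show that $\Vdash$ obeys the support clauses on $\mathrm{Sub}$, and so coincides there with $\models$.

*Constants.* If $t$ has no point of sort $\sigma$, then $(n_\sigma,\iota_10)$ is always addable by (a), so $t\Vdash n_\sigma$ by (c). Conversely, every true token of type $n_\sigma$ has the form $(n_\sigma,\iota_1u)$, because $V(N_0)=\emptyset$. By (R2), no good condition of sort $\sigma$ contains one.

*Conjunction and disjunction.* From true tokens common to the members of $t$, pairing, projection, injection and removal of an injection produce true tokens. These are addable to $t$ at all late steps by (a). Both directions of both clauses follow from (c).

*Implication, elimination.* In the same way, application shows that $t\Vdash A\to B$, $s\subseteq t$ and $s\Vdash A$ imply $s\Vdash B$.

*Implication, introduction.* Suppose that $I\Vdash A$ implies $I\Vdash B$ for all $I\subseteq t$. Let $\mathcal I=\{I\subseteq t:I\Vdash B\}$, and choose a witnessing true token $(B,b_I)$ for each $I\in\mathcal I$. Consider any step so late that:

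- these tokens are present in the relevant conditions;
- no token of type $A$ is addable to any $I\subseteq t$ with $I\nVdash A$.

Let $f$ be the program of the implication experiment with the current conditions $(c_i)_{i\in t}$ and these data. The $c_i$ are good, so this experiment is never closed. Consequently no $c_i+(A\to B,f)$ ever dies.

Let $(A,a)$ be true, and put $I=\{i\in t: c_i+(A,a)\text{ is good}\}$. Then $(A,a)$ is addable to $I$. Hence $I\Vdash A$, and so $I\in\mathcal I$. For every $i\in t\setminus I$ the condition $c_i+(A,a)$ eventually dies. The trigger therefore eventually prescribes a value. That value is some $b_J$, and it realizes $B^\circ$.

Thus $(A\to B,f)$ is true and addable to $t$. This works at every late step, so (c) gives $t\Vdash A\to B$.

Finally, $(H,h_H)$ is always addable by (a), so every team supports $H$. The demands hold by construction. ∎

If $S$ has no model, Lemmas 2 and 3 show that an index $r$ of the algorithm realizes $\Phi_S$ under every valuation. So $\Phi_S\in\mathbf R_{\rm abs}$.

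### 3.4 Provability in Markov's arithmetic

The models of $S$ are described by a first-order theory. Use unary predicates for the sorts. For each variable $p$ and each $m\ge0$, use a predicate $p_m(x_1,\dots,x_m)$ meaning $\{x_1,\dots,x_m\}\models p$. Support of any team formula by $\{x_1,\dots,x_m\}$ then unfolds into a quantifier-free formula. The axioms say that:

- the sorts partition the domain;
- $p_m(\bar x)\to p_l(\bar y)$ whenever the variables $\bar y$ are among $\bar x$;
- $\{x_1,\dots,x_m\}$ supports $H$, for each $m$;
- the demands hold.

If $S$ has no model, the completeness theorem gives a first-order refutation of finitely many of these axioms.

Fix a closed arithmetical instance $\Phi^*$ of $\Phi_S$. The realizers of the substituted sentences form an arithmetically definable valuation. Since $\mathrm{Sub}$ is finite, "true", "good" and "addable" are arithmetical predicates of their arguments and $h$.

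The proofs above can thus be carried out in Peano arithmetic. Lemma 2 is an arithmetical induction. The construction in Lemma 3, with least choices, is an arithmetical recursion. Assuming that $h$ realizes the antecedent and no answer appears, $\mathsf{PA}$ proves each of the finitely many axioms for the resulting definable structure, and so derives a contradiction. Hence $\mathsf{PA}$ proves that $r$ realizes $\Phi^*$.

We now use three standard facts [13, §§1.10, 3.2]:

- Over $\mathsf{HA}+\mathsf{MP}$, the formula "$r$ realizes $\Phi^*$" is equivalent to a negative formula.
- $\mathsf{PA}$ is conservative over $\mathsf{HA}$ for negative formulas.
- $\mathsf{HA}+\mathsf{ECT}_0$ proves every sentence equivalent to its own realizability.

Together they give $\mathsf{MA}\vdash\Phi^*$. This completes the proof of Theorem 1. ∎

## 4. Computable models give refutations

A *relational system* $\Psi$ is a finite $k$-sorted first-order theory of the following shape. There is one variable $x_\sigma$ for each sort. Each relation symbol $p$ is binary and has two distinct sorts $(\sigma,\rho)$. We write $p$ also for the atom $p(x_\sigma,x_\rho)$. The axioms are the universal closures of:

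- *clauses* $p_1\wedge\dots\wedge p_m\to q_1\vee\dots\vee q_l$, where $m\ge1$, $l\ge0$, and every variable on the right occurs on the left;
- one *initial axiom* $\exists x_\sigma\exists x_\rho\,p$;
- *extension axioms* $q\to\exists x_\rho\,p$, where $p$ has sorts $(\sigma,\rho)$ and $x_\sigma$ occurs in $q$.

Domains may be empty. A *computable model* has every domain equal to $\mathbb N$ and decidable relations.

Define a specification $S(\Psi)$, using the relation symbols as team variables. Its formula $H$ is the conjunction of

$$\Big(\bigwedge_{\pi\ne\sigma,\rho}n_\pi\to p\Big)\to p \tag{C}$$

for each symbol $p$ of sorts $(\sigma,\rho)$, and

$$p_1\wedge\dots\wedge p_m\to q_1\vee\dots\vee q_l\vee\bigvee_{\sigma\in I}n_\sigma \tag{U}$$

for each clause, where $I$ is the set of sorts occurring in the clause. The initial axiom becomes the demand $(\sigma,p,\rho)$. An extension axiom becomes $(q,\sigma,p,\rho)$.

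**Lemma 4.** A model of $S(\Psi)$ becomes a model of $\Psi$ when $p(w,w')$ is defined as $\{w,w'\}\models p$.

*Proof.* By (C), a team supports $p$ whenever its part of sorts $\sigma,\rho$ does. Take an assignment to the variables of a clause that satisfies the left side. The set of its values supports every $p_i$ and no $n_\sigma$ with $\sigma\in I$. By (U) it supports some $q_j$, and so does the relevant pair. The other axioms follow from the demands and downward closure. ∎

**Theorem 5.** If $\Psi$ has a computable model $\mathfrak A$, then $\Phi_{S(\Psi)}\notin\mathbf R$.

*Proof.* Write $\Gamma$ and $\Phi$ for $\Gamma_{S(\Psi)}$ and $\Phi_{S(\Psi)}$.

A *world* is either $0$, which has sort $0$, or a pair $(\sigma,a)$ with $1\le\sigma\le k$ and $a\in\mathbb N$, which has sort $\sigma$. A pair $(a,b)$ of sorts $(\sigma,\rho)$ *fits* every world except the worlds $(\sigma,a')$ with $a'\ne a$ and $(\rho,b')$ with $b'\ne b$. Define a valuation $V_w$ for each world $w$:

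- $V_w(e_\sigma)=\mathbb N$ if $w$ has sort $\sigma$, and $V_w(e_\sigma)=\emptyset$ otherwise;
- $V_w(p)=\{\langle a,b\rangle:(a,b)\in p^{\mathfrak A}\text{ and }(a,b)\text{ fits }w\}$;
- $V_0(g)=\mathbb N$ and $V_{(\sigma,a)}(g)=\mathbb N\setminus\{a\}$.

Thus $\kappa a$ realizes $G_\sigma$ in every world except $(\sigma,a)$.

A program $s$ is a *signal* for the world $0$ if $s\cdot0$ diverges. It is a signal for $(\sigma,a)$ if $s\cdot0=\sigma$.

**Step 1: realizing $\Gamma$.** From $s$ we compute a number $h(s)$ that realizes $\Gamma$ in every world $w$ for which $s$ is a signal. We treat the conjuncts in turn, assuming each time that the input is a realizer in $w$.

*Formula (2).* Wait for $s\cdot0=\sigma$, and return $\iota_\pi0$ for some sort $\pi\neq\sigma$.

*The translation of (U).* If one of the inputs selects $N_0$, then $w\ne0$. Return $d_C$, where $C$ is the consequent of (U). Otherwise the inputs give pairs in the relations $p_i^{\mathfrak A}$, all fitting $w$.

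If two of these pairs disagree at a sort $\sigma$, then $w$ does not have sort $\sigma$. Select $n_\sigma^\circ$, with realizer $\iota_10$. If they all agree, they define an assignment satisfying the left side of the clause. Find a true $q_j$ and select $q_j^\circ$, with the corresponding pair. That pair fits $w$.

In each remaining case we run a *main computation* in parallel with $s\cdot0$ and use whichever finishes first. If the signal finishes first, we know the nonzero sort of $w$, and can realize the consequent directly:

- For $p^\circ$, return $d_p$.
- For $G_\sigma\vee G_\rho$ or $N_\sigma\vee G_\rho$, select a disjunct whose subscript is not the sort of $w$, with realizer $0$.

It therefore suffices to give a main computation that finishes when $w=0$, and is correct in any world in which it finishes. On an intermediate result of a form not mentioned below, the main computation diverges.

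*The translation of (C).* Apply the input to the tuple with all entries $\iota_10$. If the result is $\iota_1\langle a,b\rangle$ with $(a,b)\in p^{\mathfrak A}$, return it. When $w$ has sort $0$, $\sigma$ or $\rho$, the tuple is a correct argument, so the result realizes $p^\circ$. For $w=0$ it must have the stated form. In every other world, all pairs in $p^{\mathfrak A}$ fit.

*Formula (3).* Fix $(a,b)\in p^{\mathfrak A}$. On input $f$, compute $f\cdot\iota_1\langle a,b\rangle$. The argument realizes $p^\circ$ in the worlds $0$, $(\sigma,a)$ and $(\rho,b)$.

- If the result selects $N_\sigma$, then $w\neq(\sigma,a)$. Return $\iota_1\kappa a$.
- If it selects $N_\rho$, then $w\ne(\rho,b)$. Return $\iota_2\kappa b$.

One of these cases occurs when $w=0$.

*Formula (4).* On input $\langle u,f\rangle$, compute $u\cdot0$. If it selects $q$ with a pair in $q^{\mathfrak A}$, let $a$ be the coordinate of sort $\sigma$. Find $b$ with $(a,b)\in p^{\mathfrak A}$, and compute $f\cdot\iota_1\langle a,b\rangle$.

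- If the result selects $N_\rho$, return $\iota_2\kappa b$. This is correct as before.
- If it selects $N_\sigma$, return $\iota_10$.

To check the second case, suppose $w$ had sort $\sigma$. Then $u\cdot0$ would realize $q^\circ$, which forces $w=(\sigma,a)$. So $f$ would have been given a correct argument, and could not have selected $N_\sigma$. Again one of the two cases occurs when $w=0$.

**Step 2: diagonalization.** By the recursion theorem there is a computable map $x\mapsto s_x$ such that $s_x\cdot0=\sigma$ if

$$(x\cdot x)\cdot h(s_x)=\iota_\sigma u$$

for some $u$ and some $1\le\sigma\le k$, and $s_x\cdot0$ diverges otherwise.

If $s_x\cdot0$ diverges, put $w(x)=0$. Otherwise put $w(x)=(\sigma,a)$, where $a=u\cdot0$ if this is defined, and $a=0$ if not. In both cases $s_x$ is a signal for $w(x)$, so $h(s_x)$ realizes $\Gamma$ there.

However, $(x\cdot x)\cdot h(s_x)$ does not realize $G$ in $w(x)$. In the first case it is undefined or has the wrong form. In the second, $u\cdot0$ is undefined or lies outside $V_{w(x)}(g)$. Hence

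$$\text{for no } x \text{ does } x\cdot x \text{ realize } \Phi \text{ under } V_{w(x)}. \tag{$*$}$$

**Step 3: an arithmetical instance.** For each variable $v$ of $\Phi$, the relation $y\in V_{w(x)}(v)$ is arithmetical. Define it by a formula $\nu_v(x,y)$ without $\vee$ and $\exists$. Closed formulas of this kind are realizable exactly when they are true.

Let $\Phi^*(x)$ result from $\Phi$ by substituting $\exists y\,\neg\neg\nu_v(x,y)$ for each $v$. At the numeral for $x$, the realizers of this substituted formula are the pairs $\langle y,z\rangle$ with $y\in V_{w(x)}(v)$. By induction on formulas, fixed programs convert in both directions between realizers of $\Phi^*(\bar x)$ and members of $V_{w(x)}(\Phi)$.

A realizer of $\forall x\,\Phi^*(x)$ would therefore give a program $e$ with $e\cdot x\in V_{w(x)}(\Phi)$ for all $x$. Taking $x=e$ contradicts $(*)$. ∎

## 5. Proof of Theorem A

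We use Wang's origin-constrained tiling problem [14]. An instance consists of a finite set $\mathcal T$ of tiles, horizontal and vertical compatibility relations on $\mathcal T$, and a tile $t_0$. A *tiling* is a map $\mathbb N^2\to\mathcal T$ that respects both relations and has $t_0$ at the origin.

From $M$ one can compute an instance that has no tiling if $M$ halts, and has a computable tiling otherwise. We recall the construction.

Assume that $M$ works on a one-way tape, does not start in a halting state, and never visits cell $0$, which holds a marker $\#$. Record the state in the scanned cell, so that the initial configuration is $\#\,q_0\,\square\,\square\cdots$. The next content of each cell other than cell $0$ is a function $\delta$ of that cell and its two neighbours.

The tiles are the tuples $(a,b,c,i)$, where $a,b,c$ are cell contents without a halting state, $i\in\{0,1\}$, and $c=\square$ if $i=0$. A right neighbour of $(a,b,c,i)$ has the form $(b,c,d,i)$. An upper neighbour has the form $(a',\delta(a,b,c),c',1)$, with $a'=\#$ if $a=\#$. Take $t_0=(\#,q_0,\square,0)$. Row $n$ of a tiling must spell the $n$th configuration, and the configurations do form a tiling if $M$ never halts.

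Now define a relational system $\Psi_M$ with four sorts, whose variables we call $x_0,x_1,y_0,y_1$. For $i,j\in\{0,1\}$ and $t\in\mathcal T$, its atoms are

$$E_i(x_i,x_{1-i}),\qquad F_j(y_j,y_{1-j}),\qquad P_t^{ij}(x_i,y_j).$$

The initial axiom is $\exists x_0\exists y_0\,P^{00}_{t_0}$. The extension axioms are

$$P^{00}_{t_0}\to\exists x_1E_0,\qquad P^{00}_{t_0}\to\exists y_1F_0,\qquad E_i\to\exists x_iE_{1-i},\qquad F_j\to\exists y_jF_{1-j}.$$

The clauses are:

- $E_i\wedge F_j\to\bigvee_{t\in\mathcal T}P^{ij}_t$;
- $P_t^{ij}\wedge E_i\wedge P_u^{1-i,j}\to\bot$, whenever $u$ may not lie to the right of $t$;
- $P_t^{ij}\wedge F_j\wedge P_u^{i,1-j}\to\bot$, whenever $u$ may not lie above $t$.

Read the indices $i,j$ modulo $2$. In any model, the initial and extension axioms give sequences $(a_m)$ and $(b_n)$ with

$$P^{00}_{t_0}(a_0,b_0),\qquad E_m(a_m,a_{m+1}),\qquad F_n(b_n,b_{n+1}).$$

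Place at $(m,n)$ a tile $t$ with $P_t^{mn}(a_m,b_n)$, choosing $t_0$ at the origin. The clauses show that this is possible and gives a tiling.

Conversely, a computable tiling gives a computable model. Interpret $E_i$ and $F_j$ as the successor relation, and $P^{ij}_t$ as the set of positions of $t$.

Put $\varphi_M=\Phi_{S(\Psi_M)}$. If $M$ halts, then $\Psi_M$ has no model, so $\varphi_M\in\mathbf L_0$ by Lemma 4 and Theorem 1. If $M$ does not halt, then $\varphi_M\notin\mathbf R$ by Theorem 5. ∎

## 6. Proof of Theorem B

We give a specification each of whose models distinguishes infinitely many fixed formulas.

Take three sorts, with arithmetic on sorts modulo $3$, and a symbol $L_{\sigma\rho}$ of sorts $(\sigma,\rho)$ for all $\sigma\ne\rho$. The system $\Psi_<$ has:

- the initial axiom $\exists x_1\exists x_2\,L_{12}$;
- the extension axioms $L_{\sigma-1,\sigma}\to\exists x_{\sigma+1}L_{\sigma,\sigma+1}$;
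- the clauses $L_{\sigma\rho}\wedge L_{\rho\sigma}\to\bot$ and $L_{\sigma\rho}\wedge L_{\rho\pi}\to L_{\sigma\pi}$, for distinct $\sigma,\rho,\pi$.

Interpreting every symbol as $<$ on $\mathbb N$ gives a computable model. Put $S=S(\Psi_<)$. By Theorem 5, $\Phi_S\notin\mathbf R$.

Consider any model of $S$, viewed as a model of $\Psi_<$ by Lemma 4. It has points $w_1,w_2,\dots$, where $w_i$ has sort $i$ modulo $3$ and $L(w_i,w_{i+1})$ holds. We omit the subscripts of $L$ when the arguments determine them.

If $i<j$ and $i\not\equiv j$, then $L(w_i,w_j)$. This follows by induction on $j-i$. For $j-i>1$, apply transitivity through $w_{i+1}$ if $j-i\equiv2$, and through $w_{i+2}$ if $j-i\equiv1$. Asymmetry now gives

$$L(w_i,w_j)\iff i<j\qquad(i\not\equiv j).$$

In particular the $w_i$ are distinct. A finite set of these points *spells* a word, namely its sequence of sorts in order of index. Its subteams spell exactly the subsequences of that word.

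For $\varepsilon=\pm1$, let $u^\varepsilon_{\sigma,\ell}$ be the word $\sigma,\sigma+\varepsilon,\dots,\sigma+(\ell-1)\varepsilon$ of length $\ell$. Below, "contains" and "omits" refer to subsequences.

**Lemma 6.** Let $\ell\ge2$. A word contains $u^\varepsilon_{\sigma,\ell+1}$ if and only if it has a subsequence that contains both $u^\varepsilon_{\sigma,\ell}$ and $u^\varepsilon_{\sigma+\varepsilon,\ell}$, and omits both $u^\varepsilon_{\sigma+2\varepsilon,\ell}$ and $u^{-\varepsilon}_{\sigma+\varepsilon,\ell}$.

*Proof.* Rename the letter $\sigma+i\varepsilon$ as the residue $i$, so that we may take $\sigma=0$ and $\varepsilon=1$.

For the forward direction, take the subsequence $u^+_{0,\ell+1}$ itself, with positions $0,\dots,\ell$. It contains the first two words. A copy of $u^+_{2,\ell}$ would end at position at least $\ell+1$. A copy of $u^-_{1,\ell}$ would end at position at least $2\ell-1>\ell$. So it omits both.

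Conversely, suppose $v$ has the four properties but omits $u^+_{0,\ell+1}$. Choose positions $a_0<\dots<a_{\ell-1}$ and $b_1<\dots<b_\ell$ in $v$ such that $a_i$ and $b_i$ carry the letter $i$ modulo $3$.

If $a_i<b_{i+1}$, then $a_0,\dots,a_i,b_{i+1},\dots,b_\ell$ spell $u^+_{0,\ell+1}$. So $b_{i+1}<a_i$ for all $i\le\ell-1$.

If $b_{i+2}<a_i$, then $b_2,\dots,b_{i+2},a_i,\dots,a_{\ell-1}$ spell $u^+_{2,\ell+1}$, which contains $u^+_{2,\ell}$. So $a_i<b_{i+2}$ for all $i\le\ell-2$.

Therefore

$$b_1<a_0<b_2<a_1<\dots<b_\ell<a_{\ell-1}.$$

These positions spell $u^-_{1,2\ell}$, which contains $u^-_{1,\ell}$. This is a contradiction. ∎

Define team formulas by

$$\alpha^\varepsilon_{\sigma,2}\;=\;L_{\sigma,\sigma+\varepsilon}\to n_\sigma\vee n_{\sigma+\varepsilon},$$

$$\alpha^\varepsilon_{\sigma,\ell+1}\;=\;\alpha^\varepsilon_{\sigma+2\varepsilon,\ell}\wedge\alpha^{-\varepsilon}_{\sigma+\varepsilon,\ell}\to\alpha^\varepsilon_{\sigma,\ell}\vee\alpha^\varepsilon_{\sigma+\varepsilon,\ell}.$$

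A team $t\subseteq\{w_1,w_2,\dots\}$ supports $\alpha^\varepsilon_{\sigma,\ell}$ exactly when its word omits $u^\varepsilon_{\sigma,\ell}$. For $\ell=2$, downward closure shows that the formula fails exactly when some pair in $t$ of sorts $\sigma,\sigma+\varepsilon$ supports $L_{\sigma,\sigma+\varepsilon}$. The induction step is Lemma 6.

Write $\alpha_\ell=\alpha^{+}_{1,\ell}$. For $2\le i<j$, the team $\{w_1,\dots,w_i\}$ supports $\alpha_j$ but not $\alpha_i$. Let $S_{ij}$ be $S$ with $H$ replaced by $H\wedge(\alpha_j\to\alpha_i)$. We have shown that $S_{ij}$ has no model. By Theorem 1, $\Phi_{S_{ij}}\in\mathbf L_0$.

Take a finite Heyting algebra that validates $\mathbf L_0$, and any assignment in it. For some $2\le i<j$, the formulas $\alpha_i^\circ$ and $\alpha_j^\circ$ have the same value. Then $\Phi_S$ has the same value as $\Phi_{S_{ij}}$, namely $1$. So $\Phi_S$ is valid in the algebra, although $\Phi_S\notin\mathbf R$. ∎

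## 7. A consequence for team logic

Skvortsov's logic is the logic of the Kripke frames $(\mathcal P(I)\setminus\{\emptyset\},\supseteq)$ for arbitrary sets $I$. In inquisitive terms, teams may be infinite and variables range over arbitrary questions. Whether it has the finite model property is among the questions recorded in [1, §1.1].

**Corollary 7.** Skvortsov's logic does not have the finite model property.

*Proof.* For any specification $S$, let $\Phi_S^\flat$ be $\Phi_S$ with $N_0$ replaced by $\bot$ throughout. In a model on one of these frames, give each element of $I$ the least sort $\sigma$ such that its singleton supports $e_\sigma$, or $0$ if there is none. A set supports $N_\sigma$ iff it has no element of sort $\sigma$. It supports $G_\sigma$ iff its part of sort $\sigma$ is empty or supports $g$.

Suppose $t$ supports the antecedent of $\Phi_S^\flat$ but not $G$. Its elements of nonzero sort form a team model, in which we let the empty team support every variable. Every team supports $H$. If the initial demand failed, $t$ would support the antecedent of (3), and hence $G$.

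If an extension demand failed at $w$, then $w$ together with all elements of $t$ of sort $\rho$ would support the antecedent of (4). This set does not support $N_\sigma$, so it would support $G_\rho$. Then $t$ would support $G_\rho$ too, a contradiction. So we have a model of $S$. It follows that $\Phi^\flat_S$ belongs to Skvortsov's logic whenever $S$ has no model.

Now take $S=S(\Psi_<)$ and $I=\{1,2,3\}\times\mathbb N$. Let a nonempty set support:

- $e_\sigma$ if all its elements have first coordinate $\sigma$;
- $L_{\sigma\rho}$ if some pair $(a,b)$ with $a<b$, of sorts $(\sigma,\rho)$, fits all its elements;
- $g$ if it includes no set $\{\sigma\}\times\mathbb N$.

Formula (C) holds because a pair of sorts $(\sigma,\rho)$ fits all elements of the third sort. For (U), either the witnessing pairs disagree at some sort, which is then absent from the set, or they agree and the clause applies. Formula (2) has become trivial.

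A set refuting the consequent of (3) or (4) contains some $(\sigma,a)$ and all of $\{\rho\}\times\mathbb N$. Its subset $\{(\sigma,a),(\rho,a+1)\}$ shows that it also refutes the antecedent. So (3) and (4) hold. Since $I$ does not support $G$, the formula $\Phi_S^\flat$ is refuted.

The last paragraph of Section 6 now applies to $\Phi^\flat_S$ and the formulas $\Phi^\flat_{S_{ij}}$. ∎

## 8. What remains open

Theorem A shows that the non-realizable formulas are not recursively enumerable. This contrasts with Medvedev's logic, which is $\Pi^0_1$-complete [9]. We prove no matching upper bound. In particular, we do not decide whether the realizable formulas have a recursive or a finite axiomatization (see [2]).
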